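\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\D{\mathbb{D}}
\newcommand\A{\mathcal{A}}
\newcommand\K{\mathcal{K}}
\newcommand\LL{\mathcal{L}}
\newcommand\vt{\vartheta}
\newcommand\bx{\mathbf{x}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{Remarks}{Remarks}

\title{Global branches of relative equilibria with holes for the surface quasi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the inviscid surface quasi-geostrophic equation and every $m\ge2$, we determine exactly when $m$-fold doubly connected rotating patches bifurcate from an annulus, and we continue the branches globally. No branch closes up: each consists of patches with analytic boundary, and the arc-chord constant tends to infinity along it. For $m\ge5$ each branch accumulates at a singular rotating patch. We also prove that every rotating patch satisfying the arc-chord condition has an analytic boundary.
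\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with rotating solutions of the surface quasi-geostrophic (SQG) equation
\begin{equation}\label{sqg}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=-\nabla^\perp\psi_\theta,\qquad
\psi_\theta(x)\triangleq\frac1{2\pi}\int_{\R^2}\frac{\theta(y)}{|x-y|}\,dy .
\end{equation}
By a \emph{patch domain} we mean a bounded open set $D$ whose boundary is a finite union of disjoint Jordan curves $\Gamma_j$, with $D$ lying on exactly one side of each. We write $\psi_D$ for $\psi_{\chi_D}$. The domain is a \emph{V-state} with angular velocity $\Omega$ if
\[
\Psi\triangleq\psi_D+\tfrac{\Omega}{2}|x|^2\quad\text{is constant on each }\Gamma_j .
\]
For rectifiable curves this says that $\chi_D(e^{-i\Omega t}x)$ is a weak solution of \eqref{sqg}.

For the Euler equations, V-states were obtained near the disc by Burbea \cite{Bu}, and near the annulus $\mathbb A_b=\{b<|x|<1\}$ by de la Hoz, Hmidi, Mateu and Verdera \cite{HHMV}. For the models lying between Euler and SQG this was done in \cite{HH} and \cite{HHH}; the latter paper also explores the ends of the branches numerically. Castro, C\'ordoba and G\'omez-Serrano \cite{CCG1,CCG2} treated SQG near the disc and proved that these small solutions are analytic. The annulus for SQG is the subject of Renault's paper \cite{R}. Set
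\[
S_n\triangleq\frac2\pi\sum_{k=1}^{n-1}\frac1{2k+1},\qquad
\Lambda_n(b)\triangleq\frac1b\int_0^\infty J_n(bt)J_n(t)\,dt,
\]
\[
\Delta_m(b)\triangleq\Big(\big(1+\tfrac1b\big)S_m-(1+b^2)\Lambda_1\Big)^2-4b^2\Lambda_m^2,\qquad
\Omega_m^\pm(b)\triangleq\tfrac12\Big(\big(1-\tfrac1b\big)S_m+(1-b^2)\Lambda_1\pm\sqrt{\Delta_m}\Big).
\]
Renault proved that for $m\geq N(b)$ a local curve of analytic $m$-fold V-states bifurcates from $\mathbb A_b$ at each of the values $\Omega_m^\pm(b)$. G\'omez-Serrano \cite{GS} later found stationary patches by taking $b$ as the parameter, and Hmidi, Xue and Xue \cite{HXX} extended the local theory to a large class of kernels.

As far as we know, no global continuation result is available for SQG; see \cite{Hm} for a recent account of the subject. For the Euler equations, Hassainia, Masmoudi and Wheeler \cite{HMW} continued Burbea's branches and conjectured that they accumulate at patches with right angles. Huang, Tong and Zheng \cite{HTZ} have constructed such patches for $m\ge12$ by another method, and they report that the conjecture is still open.

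Our aim is to follow the branches for \eqref{sqg} to their end. We measure self-contact by the scale invariant \emph{arc-chord constant}
\[
\A(D)\triangleq\max_j\sup_{x\ne y\in\Gamma_j}\frac{d_j(x,y)}{|x-y|}+\max_{j\ne k}\frac{\operatorname{diam}D}{\operatorname{dist}(\Gamma_j,\Gamma_k)},
\]
where $d_j(x,y)$ is the length of the shorter arc of $\Gamma_j$ joining $x$ to $y$. Our main result is the following.

\begin{theorem}\label{main}
Let $m\ge2$. There is $b_m\in(0,1)$ such that $\Delta_m(b)\ge0$ if and only if $b\le b_m$, and the following assertions hold.
\begin{enumerate}
\item The pair $(\Omega,\mathbb A_b)$ is a limit, with $C^1$ convergence of the boundaries, of doubly connected V-states whose rotational symmetry about the origin has order exactly $m$ if and only if $b\le b_m$ and $\Omega\in\{\Omega_m^\pm(b)\}$.
\item From each such pair issues a continuous curve $\sigma\in[0,\infty)\mapsto(\Omega(\sigma),D(\sigma))$ of doubly connected V-states, which has an analytic reparametrization near each of its points. The patches stay in a fixed disc, and their outer boundary is at distance $1$ from the origin. For $\sigma>0$ they have the symmetries of a regular $m$-gon, their boundary is analytic, and $|x|$ is strictly monotone along each boundary curve between two consecutive axes of symmetry. Curves issued from different pairs are disjoint, and
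\[
\lim_{\sigma\to\infty}\A(D(\sigma))=+\infty .
\]
\item If $m\ge5$, every sequence $\sigma_n\to\infty$ has a subsequence along which $\Omega(\sigma_n)\to\Omega_*$ and $\chi_{D(\sigma_n)}\to\chi_{D_*}$ in $L^1$. The set $D_*$ is not radial, $\chi_{D_*}(e^{-i\Omega_*t}x)$ is a weak solution of \eqref{sqg}, and $D_*$ is singular: it does not agree almost everywhere with any patch domain having $\A<\infty$. If $m\in\{2,3,4\}$, the same holds for every sequence $\sigma_n\to\infty$ along which the diameter of the hole is bounded below.
\end{enumerate}
\end{theorem}

The proof depends on a regularity result that needs neither symmetry nor smallness.

\begin{theorem}\label{reg}
Every V-state of \eqref{sqg} with $\A(D)<\infty$ has a real analytic boundary.
\end{theorem}

\begin{Remarks}\leavevmode
\begin{itemize}
\item The range covered in \cite{R} is $b<b_m$. Theorem \ref{main} includes the double eigenvalue $b=b_m$ and shows that the range cannot be enlarged further.
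\item In \cite{R} the conformal radii of the two boundaries are fixed along the branch. We fix instead the ratio of their amplitudes. The branches of \cite{R} are swept out by ours, see Remark \ref{sweep}. This choice is what excludes loops and permits bifurcation at $b_m$. For the Euler equations with fixed radii, loops do occur \cite{HR} and bifurcation may fail at a double eigenvalue \cite{HM}.
\item By Theorem \ref{reg}, a Lipschitz V-state of SQG has no corner, in contrast with the Euler case.
\item We do not decide whether the singularity of $D_*$ is a cusp or a contact point. For $m\le4$ we do not exclude that the hole shrinks to a point while its arc-chord constant blows up. The case $m=1$ is not considered.
\end{itemize}
\end{Remarks}

Let us outline the proofs. In terms of the tangent angle, the boundary equations are semilinear with a logarithmic principal part. They therefore take the form ``identity plus compact analytic map'' in an ordinary H\"older space. Analyticity of $C^{1,\gamma}$ solutions then follows from a Galerkin argument in the spirit of Hale and Raugel \cite{HaR}. To pass from the arc-chord condition to $C^{1,\gamma}$ we use a monotonicity formula of Weiss type \cite{W}, followed by an improvement of flatness. Such formulas were used by Allen and Smit Vega Garcia \cite{AS} for the fractional unstable obstacle problem, and by Wang, Zhang and Zhou \cite{WZZ} for Euler V-states. The branches are produced by analytic continuation, and, as in \cite{HMW}, a nodal pattern is preserved along them. Here the pattern is the positivity of a solution of the linearized equation. This positivity also prevents the patches from collapsing in the limit.

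We shall use the following notation.
\begin{itemize}
\item $\R^2$ is identified with $\C$, $x^\perp=ix$, and $\alpha$ is the polar angle.
\item $\D_r$ is the open disc of radius $r$ centered at $0$, and $\T=\R/2\pi\mathbb Z$.
\item On $\partial D$, $\nu$ is the outer normal, $T$ is a unit tangent and $dl$ is the arc length.
\item $C$ and $c$ are positive constants whose values may vary.
\end{itemize}

\section{Boundary equations}

Let $D$ be bounded by curves $\Gamma_1,\dots,\Gamma_J$ of class $C^{1,\gamma}$, and let $D_j$ be the interior of $\Gamma_j$. Then $\chi_D=\sum\epsilon_j\chi_{D_j}$ almost everywhere, with $\epsilon_j=\pm1$. Replace $|x-y|$ by $(|x-y|^2+\varepsilon^2)^{1/2}$, apply the divergence theorem and let $\varepsilon\to0$. Since $|T(x)\cdot\nu(y)|\le C|x-y|^\gamma$, we find that $\Psi|_{\partial D}$ is $C^1$ and
\begin{equation}\label{tang}
\partial_T\Psi(x)=\Omega\,x\cdot T(x)-\frac1{2\pi}\int_{\partial D}\frac{T(x)\cdot\nu(y)}{|x-y|}\,dl(y).
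\end{equation}
Parametrize $\Gamma_j$ counterclockwise with constant speed $\ell_j$, so that
\[
z_j'=i\ell_je^{i\phi_j},\qquad \phi_j(t)=t+\vt_j(t),\qquad \vt_j\in C^\gamma(\T).
\]
Then $z_j=p_j+\ell_jZ[\vt_j]$, where $p_j\in\C$ and $Z[\vt]$ is the primitive with zero mean of $ie^{i\phi}-\frac1{2\pi}\int_\T ie^{i\phi}$. Formula \eqref{tang} becomes $\partial_T\Psi(z_j(t))=F_j(t)$, with
\[
F_j\triangleq\epsilon_jI[\vt_j]+\Omega\,z_j\cdot ie^{i\phi_j}
+\sum_{k\ne j}\frac{\epsilon_k\ell_k}{2\pi}\int_\T\frac{\sin(\phi_j(t)-\phi_k(t'))}{|z_j(t)-z_k(t')|}\,dt',
\]
\[
I[\vt](t)\triangleq\frac1{2\pi}\int_{-\pi}^\pi\frac{\sin(\phi(t)-\phi(t+h))}{|h|\,q(t,h)}\,dh,\qquad
q(t,h)\triangleq\Big|\int_0^1e^{i\phi(t+yh)}dy\Big|.
\]
So the V-state equations are $F=0$. These formulas make sense even when $e^{i\phi_j}$ does not have zero mean. We collect the parameters in $\lambda=(\Omega,\ell,p)$, and we let $\mathcal O$ be the open set of those $(\lambda,\vt)$ for which each $q$ is positive on $\T\times[-\pi,\pi]$ and the curves $z_j$ are disjoint.

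Now let $D$ be a V-state, and move its boundary with a velocity $X\in C^1(\partial D;\R^2)$. The same regularization shows that the variation of $\Psi$ at the moving point $x$ is
\begin{equation}\label{var}
\frac1{2\pi}\int_{\partial D}\frac{(X(y)-X(x))\cdot\nu(y)}{|x-y|}\,dl(y)+\Omega\,x\cdot X(x)=\LL(X\cdot\nu)(x),
\end{equation}
where
\[
\LL v(x)\triangleq\frac1{2\pi}\int_{\partial D}\frac{v(y)-v(x)\,\nu(x)\cdot\nu(y)}{|x-y|}\,dl(y)+\Omega\,(x\cdot\nu(x))\,v(x).
\]
The equality in \eqref{var} holds because the tangential part of $X(x)$ drops out, by the vanishing of \eqref{tang}. Rotations leave the boundary values of $\Psi$ unchanged, and so
\begin{equation}\label{jacobi}
\LL w=0,\qquad w\triangleq x^\perp\cdot\nu .
\end{equation}

\section{Tools}

\subsection{Analytic continuation}
We use the theory of Dancer \cite{Da} and Buffoni and Toland \cite{BT} in the following form.

\begin{theorem}\label{BT}
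Let $E,E'$ be Banach spaces, let $\mathcal U\subset\R\times E$ be open, and let $\mathcal G:\mathcal U\to E'$ be real analytic. Assume that:
\begin{itemize}
\item $\partial_x\mathcal G$ is Fredholm of index zero on $\mathcal G^{-1}(0)$;
\item $\mathcal U$ is the union of bounded closed sets $\mathcal Q_n$, each of which meets $\mathcal G^{-1}(0)$ in a compact set;
\item $\mathcal G(0,x_0)=0$ and $\partial_x\mathcal G(0,x_0)$ is invertible.
\end{itemize}
Then the half $s\ge0$ of the local curve of zeros $(s,x(s))$ extends to a continuous curve $\mathbf c:[0,\infty)\to\mathcal G^{-1}(0)$, which has an analytic reparametrization near each point. Either $\mathbf c$ is periodic, or it eventually leaves each $\mathcal Q_n$. If $\mathbf c(\sigma_1)=\mathbf c(\sigma_2)$ with $\sigma_1<\sigma_2$, and if at this point $s\neq0$ and $\partial_x\mathcal G$ is invertible, then $\sigma_2-\sigma_1$ is a period of $\mathbf c$.
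\end{theorem}

This is \cite[Theorem 9.1.1]{BT}, with the compactness assumption formulated as in \cite[Theorem 6]{CSV}, applied to the map $(\mu;s,y)\mapsto(\mathcal G(s,x_0+y),\,s(\mu-s))$. That map bifurcates from a simple eigenvalue at $\mu=0$, and $\mu=s$ along the whole curve by analyticity.

\subsection{Function spaces}
We work in $C^\gamma(\T)$, where $\gamma\in(0,\frac12]$ is the absolute constant of Lemma \ref{flat} below. The operator
\[
\mathbb L f(t)\triangleq\frac1{2\pi}\int_{-\pi}^\pi\frac{f(t)-f(t+h)}{2|\sin(h/2)|}\,dh
\]
has symbol $\mu_n=\frac2\pi\sum_{k=0}^{|n|-1}\frac1{2k+1}$. The sequence $(1+\mu_n)^{-1}$, $n\ge0$, is convex and tends to zero. By \cite[Chapter V, Theorem 1.5]{Z}, $(1+\mathbb L)^{-1}$ is therefore the convolution with an even function $\K\in L^1(\T)$. Approximating $\K$ in $L^1$ by trigonometric polynomials, we see that this convolution is compact on $C^\gamma$. We also see that translations act continuously on its range.

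\subsection{Special functions and kernels}
With $d(\alpha)\triangleq|1-be^{i\alpha}|$ we have the classical formulas (see \cite{HHH,R})
\begin{equation}\label{Lam}
\Lambda_n(b)=\frac1{\pi b}\int_0^\pi\frac{\cos n\alpha}{d(\alpha)}\,d\alpha
=\frac{b^{n-1}}{\pi}\int_0^1\frac{y^{n-1/2}\,dy}{\sqrt{(1-y)(1-b^2y)}} .
\end{equation}
Thus, for $n\ge1$, $\Lambda_n$ is positive and strictly decreasing in $n$, satisfies $\Lambda_n'(b)>0$, is bounded as $b\to0$ and is unbounded as $b\to1$. We shall also need
\[
\psi_{\D_r}(x)=\tfrac2\pi r\quad\text{for }|x|=r,\qquad \psi_{\D_1}(x)=1-\tfrac14|x|^2+O(|x|^4).
\]

Let $m\ge2$ and $\Sigma\triangleq\{0<\alpha<\pi/m\}$. Let $\mathcal D_m$ be the group generated by the reflections in the sides of $\Sigma$. We call a function or measure $f$ \emph{alternating} if $f(gx)=(\det g)f(x)$ for all $g\in\mathcal D_m$. In that case
\[
\psi_f(x)=\int_\Sigma G(x,y)f(y)\,dy,\qquad G(x,y)\triangleq\frac1{2\pi}\sum_{g\in\mathcal D_m}\frac{\det g}{|x-gy|}.
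\]
The kernel $G$ is a multiple of the Dirichlet Green function of the wedge $\Sigma\times\R\subset\R^3$. Hence $G>0$ on $\Sigma\times\Sigma$. By Hopf's lemma, $G(x,y)\ge c\operatorname{dist}(x,\partial\Sigma)$ for $x$ near a point of $\partial\Sigma\setminus\{0\}$ and $y$ in a compact subset of $\Sigma$.

\section{Regularity of the functional and of the V-states}

\subsection{Analyticity of the functional}
Set $H_j\triangleq(1+\mathbb L)\vt_j-\epsilon_jF_j$. The equations $F=0$ are equivalent to
\begin{equation}\label{fix}
\vt=\K*H(\lambda,\vt).
\end{equation}

\begin{proposition}\label{Han}
The map $H:\mathcal O\to(C^\gamma)^J$ is real analytic. It is bounded on every set where $\lambda$, $\|\vt\|_{C^\gamma}$, $1/q$ and the inverse distances between the curves are bounded.
\end{proposition}

\begin{proof}
The rotation and interaction terms are nonsingular, so only $I[\vt]-\mathbb L\vt$ requires attention. Put $u_h=\phi(t)-\phi(t+h)$. Since $h/|h|$ has zero mean,
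\[
I[\vt]-\mathbb L\vt=\frac1{2\pi}\int_{-\pi}^\pi\Big\{\frac{(q^{-1}-1)\sin u_h+u_h\big(\frac{\sin u_h}{u_h}-1\big)}{|h|}
+(u_h+h)\Big(\frac1{|h|}-\frac1{2|\sin(h/2)|}\Big)\Big\}dh .
\]
Moreover $q^2=\int_0^1\!\int_0^1\cos\big(\phi(t+yh)-\phi(t+y'h)\big)dy\,dy'$. These expressions extend to complex $\vt$ as long as $\operatorname{Re}q^2\ge c$.

As functions of $t$, the four factors $q^{-1}-1$, $\sin u_h$, $u_h$ and $\frac{\sin u_h}{u_h}-1$ are bounded in $C^\gamma$ and are $O(|h|^\gamma)$ in $L^\infty$. A product of two of them is therefore $O(|h|^\gamma)$ in $C^\gamma$, and the integrand is $O(|h|^{\gamma-1})$ in $C^\gamma$. This gives the bound, in a complex neighborhood of each point. The value at each $t$ is holomorphic in $\vt$, so Cauchy's formula gives holomorphy with values in $C^\gamma$.
\end{proof}

By \eqref{fix}, a family of solutions satisfying these bounds is relatively compact in $C^\gamma$.

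\begin{proposition}\label{gal}
If $(\lambda,\vt)\in\mathcal O$ solves \eqref{fix}, then $\vt$ is real analytic. Near each solution there is an analytic map $\Xi$, with values in $(C^\gamma)^J$, such that $\vt'=\Xi(\lambda,\vt)$ for all nearby solutions.
\end{proposition}

\begin{proof}
Shifting the parameter of the curves replaces $\vt$ by $\vt^\tau=\vt(\cdot+\tau)+\tau$, and $H(\lambda,\vt^\tau)=H(\lambda,\vt)(\cdot+\tau)+\tau$. Write $\K=\K_0+\K_1$, where $\K_0$ is a trigonometric polynomial and $\K_1$ is so small in $L^1$ that $\K_1*\partial_\vt H$ has norm at most $\frac12$ near the given solution. Then
\[
\vt^\tau-\K_1*H(\lambda,\vt^\tau)=\big(\K_0*H(\lambda,\vt)\big)(\cdot+\tau)+\tau\,\K_0*1 .
\]
The right side is an analytic function of $\tau$ with values in $C^\gamma$. The map $\mathrm{Id}-\K_1*H(\lambda,\cdot)$ is a local analytic diffeomorphism, and $\tau\mapsto\vt^\tau$ is continuous in $C^\gamma$ by \eqref{fix}. Hence $\tau\mapsto\vt^\tau$ is analytic near $0$, and so $\vt$ is analytic. Differentiating at $\tau=0$ gives
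\[
\vt'+1=(\mathrm{Id}-\K_1*\partial_\vt H)^{-1}\big(\K_0'*H+\K_0*1\big),
\]
which defines $\Xi$.
\end{proof}

\subsection{From the arc-chord condition to H\"older regularity}
Let $D$ be a V-state and $x_0\in\partial D$. In this subsection we move the origin to $x_0$. Let $r_0$ be such that $|\Omega|r_0\le1$ and $\D_{r_0}$ meets only one boundary curve. For $\bx=(x,x_3)$ in the upper half space, set
\[
U(\bx)\triangleq\frac1{2\pi}\int_D\Big(\frac1{|\bx-y|}-\frac1{|y|}\Big)dy+\Omega\big(x_0\cdot x+\tfrac12|x|^2-x_3^2\big).
\]
This function is harmonic. On $\{x_3=0\}$ we have $-\partial_3U=\chi_D$ and $U=\Psi-\Psi(x_0)$, so $U$ vanishes on $\partial D\cap\D_{r_0}$. For every $r>0$,
\begin{equation}\label{dec}
U(\bx)=V(r)\cdot x+\frac1{2\pi}\int_D\mathcal P_r(\bx,y)\,dy+\Omega\big(\tfrac12|x|^2-x_3^2\big),
\end{equation}
where
\[
V(r)\triangleq\Omega x_0+\frac1{2\pi}\int_{D\setminus\D_r}\frac{y}{|y|^3}\,dy,\qquad
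\mathcal P_r(\bx,y)\triangleq\frac1{|\bx-y|}-\frac1{|y|}-\chi_{\{|y|>r\}}\frac{x\cdot y}{|y|^3}.
\]
For $|\bx|\le r\le|y|/2$ we have $|\mathcal P_r|+r|\nabla_\bx\mathcal P_r|\le Cr^2|y|^{-3}$. Put $U_r(\bx)=U(r\bx)/r$. It follows that, in the unit half ball $B_1^+$ and for $r\le r_0$,
\begin{equation}\label{rem}
|U_r-V(r)\cdot x|\le C,\qquad|\nabla(U_r-V(r)\cdot x)|\le C(1+|\log x_3|),
\end{equation}
with an absolute constant $C$.

For a unit vector $e$ let $\Pi_e=\{x\cdot e>0\}$. We say that $D$ is \emph{$(\eta,e)$-flat in $\D_r$} if $D$ and $\Pi_e$ coincide in $\D_r\cap\{|x\cdot e|>\eta r\}$.

\begin{lemma}\label{flat}
There are absolute constants $\gamma\in(0,\frac12]$, $M$ and $C$ with the following property. Suppose that $r_1\le r_0$ and
\begin{equation}\label{start}
|V(r_1)|\ge M,\qquad D\text{ is }\big(\tfrac1{100},\,V(r_1)/|V(r_1)|\big)\text{-flat in }\D_{r_1}.
\end{equation}
Then there is a unit vector $e$ such that $D$ is $(C(r/r_1)^\gamma,e)$-flat in $\D_r$ for all $r\le r_1$.
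\end{lemma}

\begin{proof}
Let $\rho_k=2^{-k}r_1$, $\eta_k=2^{-\gamma k}/100$, $V_k=V(\rho_k)$ and $e_k=V_k/|V_k|$. We prove by induction that $|V_k|\ge M+k/10$ and that $D$ is $(\eta_k,e_k)$-flat in $\D_{\rho_k}$. Assume this up to the index $k$. Comparing $D$ with $\Pi_{e_k}$ in $\D_{\rho_k}\setminus\D_{\rho_{k+1}}$ gives
\[
\big|V_{k+1}-V_k-\tfrac{\log2}{\pi}e_k\big|\le3\eta_k .
\]
Hence $|V_{k+1}|\ge|V_k|+\frac1{10}$ and $|e_{k+1}-e_k|\le6\eta_k/M$. If $M$ is large in terms of $\gamma$, then $|e_{k+1}-e_i|\le\eta_i$ for all $i\le k$. So $D$ is $(2\eta_i,e_{k+1})$-flat in $\D_{\rho_i}$ for these $i$.

Put $\rho=\rho_{k+1}$ and $\Pi=\Pi_{e_{k+1}}$. Let $x\in\partial D\cap\D_\rho$ and $s=x\cdot e_{k+1}$. An integration in polar coordinates about $x$ gives
\[
\int_\Pi\mathcal P_\rho(x,y)\,dy=2s\log(2\rho/|s|),
\]
which has the sign of $s$. Since $U(x)=0$, we deduce from \eqref{dec} that
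\[
|V_{k+1}|\,|s|\le\int_{D\triangle\Pi}|\mathcal P_\rho(x,y)|\,dy+\rho^2/r_1 .
\]
In $\D_{2\rho}$ the set $D\triangle\Pi$ lies in a strip of half-width $4\eta_k\rho$, and it contributes at most $C\rho\eta_k\log(1/\eta_k)$. For $i<k$, the ring $\D_{\rho_i}\setminus\D_{\rho_{i+1}}$ contributes at most $C\eta_i\rho^2/\rho_i$. The exterior of $\D_{r_1}$ contributes at most $C\rho^2/r_1$. As $\gamma\le\frac12$, summation yields
\[
|s|\le\rho\eta_k\,\frac{C_1(5+\gamma k)}{M+k/10},
\]
with $C_1\ge1$ independent of $\gamma$ and $M$. Choose $\gamma=1/(20C_1)$, and then $M\ge10C_1$ as large as required above. We get $|s|\le\rho\eta_k/2\le\rho\eta_{k+1}$. Thus the two caps of $\D_\rho$ outside the strip $\{|x\cdot e_{k+1}|\le\eta_{k+1}\rho\}$ do not meet $\partial D$. Flatness in $\D_{\rho_k}$ determines which of them lies in $D$, and the induction is complete. The lemma follows with $e=\lim e_k$.
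\end{proof}

Suppose that \eqref{start} holds, with the same $r_1$, at every point $x$ of a boundary curve $\Gamma$, and call $e(x)$ the resulting vector. Comparing half planes at scale $|x-y|$, we get for nearby $x,y\in\Gamma$
\[
|(y-x)\cdot e(x)|\le C|x-y|\,(|x-y|/r_1)^\gamma,\qquad|e(x)-e(y)|\le C(|x-y|/r_1)^\gamma .
\]
Near $x$, a line parallel to $e(x)$ meets $\Gamma$ at least once by flatness, and at most once by these inequalities. Therefore
\begin{equation}\label{graph}
\text{within distance }cr_1\text{ of each of its points, }\Gamma\text{ is a graph with controlled }C^{1,\gamma}\text{ norm.}
\end{equation}

\begin{corollary}\label{stab}
Let $(\Omega^n,D^n)$ be V-states in a fixed disc, with $\Omega^n$ bounded and $\chi_{D^n}\to\chi_{D'}$ in $L^1$. Suppose that a component $\Gamma^n$ of $\partial D^n$ converges in the Hausdorff distance to a smooth Jordan curve $\Gamma$, that the other components stay away from $\Gamma$, and that near $\Gamma$ the set $D'$ is one side of $\Gamma$. Then, for large $n$, the curves $\Gamma^n$ satisfy uniform arc-chord and $C^{1,\gamma}$ bounds.
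\end{corollary}

\begin{proof}
For $D'$ and a point of $\Gamma$ we have $V(r)=-\frac1\pi\log(1/r)\,\nu+O(1)$. If we first fix $r_1$ small and then take $n$ large, \eqref{start} holds at every point of $\Gamma^n$. Now apply \eqref{graph}, which also bounds the length of $\Gamma^n$ by a covering argument.
\end{proof}

\begin{proposition}\label{apriori}
Let $K\ge1$, and let $D$ be a V-state contained in the disc of radius $K$ about its center of rotation. Assume that $|\Omega|\le K$, $\A(D)\le K$ and $\operatorname{diam}\Gamma_j\ge1/K$ for all $j$. Then $\partial D$ is of class $C^{1,\gamma}$, and the $C^\gamma$ seminorms of the $\vt_j$ are bounded in terms of $K$.
\end{proposition}

\begin{proof}
We may take $r_0=K^{-2}/2$. It suffices to establish \eqref{start} with $r_1=r_1(K)$.

\emph{Step 1: monotonicity formula.} Let $\partial^+B_r$ be the upper half sphere of radius $r$, and set
\[
\mathcal E(r)=\int_{B_r^+}|\nabla U|^2,\qquad\mathcal J(r)=\int_{D\cap\D_r}U,\qquad
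W(r)=r^{-3}(\mathcal E-2\mathcal J)-r^{-4}\int_{\partial^+B_r}U^2 .
\]
As $x_3\to0$, $\nabla U(\cdot,x_3)$ converges in $L^2_{\rm loc}$, because the Riesz transforms of $\chi_D$ belong to $L^2$. The trace of $U$ is continuous, belongs to $H^1_{\rm loc}$ and vanishes on $\partial D\cap\D_{r_0}$. Hence $\nabla(\chi_DU)=\chi_D\nabla U$ in $\D_{r_0}$. Apply the identities of Green and Rellich in $B_r^+\cap\{x_3>\varepsilon\}$ and let $\varepsilon\to0$. For almost every $r<r_0$ we obtain
\[
\mathcal E=\mathcal J+\int_{\partial^+B_r}U\partial_rU,\qquad
r\mathcal E'-\mathcal E=2r\int_{\partial^+B_r}(\partial_rU)^2+2(r\mathcal J'-2\mathcal J).
\]
It follows that
\begin{equation}\label{weiss}
W'(r)=2r^{-5}\int_{\partial^+B_r}(\bx\cdot\nabla U-U)^2 .
\end{equation}
A function $l=V\cdot x$ satisfies $\int_{B_1^+}\nabla l\cdot\nabla f=\int_{\partial^+B_1}lf$ for every $f\in H^1$. Together with \eqref{rem}, this gives
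\begin{equation}\label{WV}
W(r)=-2V(r)\cdot\int_{\D_1\cap D/r}x\,dx+O(1).
\end{equation}
In particular $W(r_0)\le C(K)$.

\emph{Step 2: $W(r)\to-\infty$ as $r\to0$, uniformly in $D$ and $x_0$.} Otherwise there are V-states $D^n$ satisfying the hypotheses, and boundary points, for which $W_n(4^{-n^2}r_0)\ge-C$. By monotonicity we can find $\rho_n\le2^{-n}r_0$ such that $W_n(2^n\rho_n)-W_n(2^{-n}\rho_n)\le C/n$.

Dilate by $1/\rho_n$, and parametrize the curve through the origin by arc length. By the arc-chord condition, a subsequence converges locally uniformly to a bi-Lipschitz map $z:\R\to\C$, while the rest of the boundary escapes to infinity. The complement of $z(\R)$ has two components, whose common boundary $z(\R)$ is a null set. After a further extraction, $\chi_{D^n/\rho_n}\to\chi_E$ almost everywhere, where $E$ is a union of these components. Passing to the limit in Green's formula, we see that $\nabla\chi_E$ is the image under $z$ of the measure $\pm iz'(s)\,ds$, which is not zero. So $E$ is exactly one component.

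By \eqref{dec}, the rescaled functions $U_{\rho_n}$, minus their linear parts $V(\rho_n)\cdot x$, converge in $C^1_{\rm loc}(\{x_3>0\})$ to
\[
u(\bx)=\frac1{2\pi}\int_E\mathcal P_1(\bx,y)\,dy .
\]
Linear functions do not contribute to \eqref{weiss}, so $u$ is homogeneous of degree one. Since $-\partial_3u$ is the Poisson integral of $\chi_E$, the set $E$ is a cone. Being connected, with nonempty exterior, it is a sector with opening in $(0,2\pi)$. But then
\[
u(\bx)-\tfrac12u(2\bx)=\frac1{2\pi}\,x\cdot\int_{E\cap(\D_1\setminus\D_{1/2})}\frac{y}{|y|^3}\,dy
\]
does not vanish identically. This is a contradiction.

\emph{Step 3.} By Step 2 and \eqref{WV}, we can choose $r_1=r_1(K)$ so that $V\cdot\int_{\D_1\cap D/r_1}x\,dx$ is as large as we wish, where $V=V(r_1)$. In particular $|V|$ is large. By \eqref{rem}, the boundary of $D/r_1$ in $\D_1$ lies in the strip $\{|V\cdot x|\le C\}$. Each of the two remaining caps is contained in $D/r_1$ or disjoint from it, and the strip contributes only $O(1)$ to the integral above. That integral can be large and positive only if the cap $\{V\cdot x>C\}$ is inside and the other cap is outside. This is \eqref{start}.
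\end{proof}

Theorem \ref{reg} follows from Propositions \ref{apriori} and \ref{gal}.

\section{Study of the linearized operator}

\subsection{Linearized operator}
The annulus $\mathbb A_b$ corresponds to $J=2$, $\epsilon=(1,-1)$, $\ell=(1,b)$, $p=0$ and $\vt=0$. There $H=0$ for every $\Omega$, and we set $\mathcal T\triangleq\mathrm{Id}-\K*\partial_\vt H$. The following matrix was computed in conformal variables in \cite{R}:
\[
M_n\triangleq\begin{pmatrix}A_n&-b^2\Lambda_n\\ b\Lambda_n&bC_n\end{pmatrix},\qquad
A_n\triangleq\Omega-S_n+b^2\Lambda_1,\quad C_n\triangleq\Omega+\frac{S_n}b-\Lambda_1 .
\]

\begin{proposition}\label{lin}
Let $n\ge2$. To first order, the perturbation $\vt_j=\frac{n^2-1}{n\ell_j}x_j\sin nt$ displaces $\Gamma_j$ radially by $x_j\cos nt$, and it changes $(F_1,bF_2)^\top$ by $-nM_n(x_1,x_2)^\top\sin nt$. The same holds after any shift of $t$. For the unit disc, $M_n$ is replaced by $\Omega-S_n$.
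\end{proposition}

\begin{proof}
The derivative of $Z$ at $0$ in the direction $\sin nt$ is $\frac{e^{i(n+1)t}}{2(n+1)}+\frac{e^{-i(n-1)t}}{2(n-1)}$. Its radial component is $\frac n{n^2-1}\cos nt$. Now apply \eqref{var} with $X\cdot\nu=\epsilon_jx_j\cos nt$ on $\Gamma_j$. Since $\mu_n-\mu_1=S_n$, the first formula in \eqref{Lam} shows that the variation of $\Psi(z_j(t))$ is the $j$-th component of $M_n(x_1,x_2)^\top\cos nt$. Finally, $\ell_jF_j$ is the derivative of $\Psi(z_j(t))$ with respect to $t$.
\end{proof}

On the modes $n\ge2$, the kernel of $\mathcal T$ is therefore described by the kernels of the matrices $M_n$.

\subsection{Structure of the eigenvalues}
We have $\det M_n=b(A_nC_n+b^2\Lambda_n^2)$, whose roots in $\Omega$ are $\Omega_n^\pm$. Also $\Delta_n=E_n^-E_n^+$, where
\[
E_n^\pm\triangleq C_n-A_n\pm2b\Lambda_n=\big(1+\tfrac1b\big)S_n-(1+b^2)\Lambda_1\pm2b\Lambda_n .
\]
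The analysis in \cite{R} covers the case $E_n^->0$. The next lemma shows that $\Delta_n$ cannot be positive for any other reason.

\begin{lemma}\label{Eplus}
For all $n\ge2$ and $b\in(0,1)$ we have $E_n^+>0$.
\end{lemma}

\begin{proof}
Let $g(\alpha)=2\sin(\alpha/2)/d(\alpha)$. Then $g(0)=0$, $g(\pi)=\frac2{1+b}$ and $g'=(1-b)^2\cos(\alpha/2)\,d^{-3}$. By \eqref{Lam} and an integration by parts,
\[
b(\Lambda_n-\Lambda_{n+1})=\frac1\pi\int_0^\pi g\sin\big((n+\tfrac12)\alpha\big)d\alpha
=\frac{2}{\pi(2n+1)}\int_0^\pi g'\cos\big((n+\tfrac12)\alpha\big)d\alpha .
\]
Since $S_{n+1}-S_n=\frac2{\pi(2n+1)}$ and $1+\frac1b>\frac4{1+b}=2\int_0^\pi g'$, we get for $n\ge1$
\[
E_{n+1}^+-E_n^+>\frac{4(1-b)^2}{\pi(2n+1)}\int_0^\pi\frac{\cos(\alpha/2)\,\big(1-\cos((n+\frac12)\alpha)\big)}{d^3}\,d\alpha>0 .
\]
Another integration by parts gives $E_1^+=-(1-b)^2\Lambda_1=-\frac{(1-b)^2}\pi\int_0^\pi d^{-3}\sin^2\alpha\,d\alpha$. With $y=\cos(\alpha/2)$,
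\[
\tfrac43\,y\big(1-\cos\tfrac{3\alpha}2\big)-\sin^2\alpha=\tfrac43\,y(1-y^3)\ge0 .
\]
Hence $E_2^+>0$, and the lemma follows.
\end{proof}

\begin{proposition}\label{spec}
Let $m\ge2$.
\begin{enumerate}
\item There is $b_m\in(0,1)$ such that $\Delta_m(b)\ge0$ if and only if $b\le b_m$.
\item If $\det M_m=0$, then $\ker M_m$ is spanned by $(\kappa,-1)$ for some $\kappa>0$, and $\det M_n\ne0$ for every $n\ge2$ with $n\ne m$.
\item For each $\kappa>0$, the map $(b,\Omega)\mapsto M_m(\kappa,-1)^\top$ has exactly one zero in $(0,1)\times\R$, and its Jacobian does not vanish there.
\end{enumerate}
\end{proposition}

\begin{proof}
The equation $M_m(\kappa,-1)^\top=0$ reads $A_m=-b^2\Lambda_m/\kappa$ and $C_m=\kappa\Lambda_m$. Eliminating $\Omega$, we find
\[
\big(1+\tfrac1b\big)S_m-(1+b^2)\Lambda_1-\big(\kappa+\tfrac{b^2}\kappa\big)\Lambda_m=0 .
\]
The left side has a negative derivative in $b$, and it runs from $+\infty$ to $-\infty$. This proves (3). The function $E_m^-$ behaves in the same way, so (1) follows from Lemma \ref{Eplus}.

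If $\det M_m=0$, then $A_mC_m=-b^2\Lambda_m^2$, and so $|C_m-A_m|\ge2b\Lambda_m$. Lemma \ref{Eplus} forces $A_m<0<C_m$, which gives the form of the kernel. For $n>m$ we have $A_n<A_m$, $C_n>C_m$ and $\Lambda_n<\Lambda_m$, whence $\det M_n<0$. Exchanging the roles of $m$ and $n$ settles the case $2\le n<m$.
\end{proof}

\subsection{The necessary condition}
We prove the ``only if'' part of Theorem \ref{main}(1); the ``if'' part is contained in Theorem \ref{main}(2).

Let $(\Omega^k,D^k)\to(\Omega,\mathbb A_b)$, with rotational symmetry of order exactly $m$. Then $p=0$. We choose the parametrizations so that the functions $\vt^k_j$, which are $2\pi/m$-periodic, have zero mean. By Proposition \ref{apriori} and compactness, $\vt^k\to0$ in $C^\gamma$. The operator $\mathcal T$ is a compact perturbation of the identity, so it is bounded below on any closed subspace on which it is injective.

If $\det M_n\neq0$ for all multiples $n$ of $m$, then \eqref{fix} gives $\vt^k=0$ for large $k$, which is excluded. So $\det M_n=0$ for a multiple $n$ of $m$, and this $n$ is unique by Proposition \ref{spec}. The function $\vt^k(\cdot+2\pi/n)$ describes a rotated copy of $D^k$, and it solves \eqref{fix} with the same parameters. Its difference with $\vt^k$ has no $n$-th mode, and therefore vanishes for large $k$. Thus $D^k$ is $n$-fold symmetric, and $n=m$.

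\section{Proof of Theorem \ref{main}}

\subsection{The nodal pattern}
Let $\mathcal X_m$ be the space of pairs of odd $2\pi/m$-periodic functions in $C^\gamma$. For $\vt\in\mathcal X_m$ and $p=0$, the functions $e^{i\phi_j}$ have zero mean, the curves are invariant under $\mathcal D_m$, and $H(\lambda,\vt)\in\mathcal X_m$. We call such a configuration \emph{symmetric} if the $z_j$ are Jordan curves, $\Gamma_2\subset D_1$ and $z_j(0)>0$.

A point of an axis is its own mirror image. By injectivity, $\Gamma_j$ meets the axes only at the points $z_j(k\pi/m)$. So $z_j$ maps $(0,\pi/m)$ onto $\Gamma_j\cap\Sigma$, and it meets the sides of $\Sigma$ orthogonally. The function $w$ of \eqref{jacobi} is alternating, and
\[
w_j(t)\triangleq w(z_j(t))=-\frac{\epsilon_j}{2\ell_j}\,\partial_t|z_j|^2 .
\]
We call a symmetric V-state \emph{monotone} if $w_j>0$ on $(0,\pi/m)$ and $w_j'(0)>0>w_j'(\pi/m)$ for $j=1,2$.

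\begin{lemma}\label{nodal}
Let $D$ be a symmetric V-state.
\begin{enumerate}
\item If $w\ge0$ on $\partial D\cap\Sigma$ and $w\not\equiv0$, then $D$ is monotone.
\item Suppose that $D$ is monotone. Let $v$ be an alternating Lipschitz function on $\partial D$ that vanishes near the axes and is positive somewhere in $\Sigma$. Then there is $x\in\partial D\cap\Sigma$ with $v(x)>0$ and $\LL v(x)\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $f$ is alternating and Lipschitz and vanishes at $x\in\partial D\cap\Sigma$, then
\begin{equation}\label{mp}
\LL f(x)=\int_{\partial D\cap\Sigma}G(x,y)f(y)\,dl(y).
\end{equation}

(1) By \eqref{jacobi} and \eqref{mp}, $w$ has no zero in $\Sigma$. Suppose that $w'$ vanishes at a point $x_0\in\partial D\cap\partial\Sigma$. Let $x\in\partial D\cap\Sigma$ be at a small distance $\delta$ from $x_0$. Since $w$ is smooth and odd about $x_0$, we have $w=O(\delta^3)$ and $w'=O(\delta^2)$ within distance $2\delta$ of $x_0$. In $\LL w(x)$, remove the arc $\{|y-x|<\delta/2\}$ and its images under $\mathcal D_m$, and then discard the terms containing $w(x)$. The error is $O(\delta^3\log\frac1\delta)$. What remains is the integral of $G(x,\cdot)w\ge0$ over the rest of $\partial D\cap\Sigma$. By Hopf's lemma it is at least $c\delta$, which contradicts $\LL w=0$.

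(2) Let $x$ be a point of $\partial D\cap\Sigma$ where $v/w$ attains its maximum $N>0$, and apply \eqref{mp} to $f=Nw-v$.
\end{proof}

\subsection{A priori estimates}
The amplitudes of a symmetric configuration are
\[
a_1\triangleq|z_1(0)|-|z_1(\pi/m)|,\qquad a_2\triangleq|z_2(\pi/m)|-|z_2(0)| .
\]
Let $D$ be a monotone V-state. Let $P_j$ and $Q_j$ be the points of $\Gamma_j\cap\overline\Sigma$ that are farthest from and nearest to the origin. A dilation of $D$ by a factor $\rho$ replaces $\Omega$ by $\Omega/\rho$. We say that $D$ is \emph{normalized} if $|Q_1|=1$, and we then put $\beta\triangleq|P_2|$. The points $Q_1$ and $P_2$ lie on the same ray, so $\beta<1$ and
\[
\D_{\beta-a_2}\subset D_2\subset\D_\beta,\qquad\D_1\subset D_1\subset\D_{1+a_1},\qquad\operatorname{dist}(\Gamma_1,\Gamma_2)=1-\beta .
\]
If $a_1=\kappa a_2$, then $a_1<\kappa\beta$ and $D\subset\D_{1+\kappa}$.

\begin{lemma}\label{bounds}
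Let $D$ be a normalized monotone V-state with $a_1=\kappa a_2$.
\begin{enumerate}
\item If $1-\beta\ge\delta$, then $-C\le\Omega\le C/\beta$, with $C=C(\kappa,\delta)$.
\item If $\beta\le\frac14$, then $\Omega+c\beta^{-3}|D_2|\le\frac12+C\beta$, with $C=C(\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The boundary condition gives $\frac\Omega2(|P_j|^2-|Q_j|^2)=\psi_D(Q_j)-\psi_D(P_j)$. Comparison with the inscribed and circumscribed discs gives
\[
\psi_{D_j}(P_j)-\psi_{D_j}(Q_j)\le\tfrac2\pi a_j .
\]
For $k\ne j$, the function $\psi_{D_k}$ differs near $\Gamma_j$ by $O(a_k)$ from a radial Lipschitz function. Hence $|\psi_{D_k}(P_j)-\psi_{D_k}(Q_j)|\le C(a_1+a_2)$. The case $j=1$ gives the lower bound for $\Omega$, and the case $j=2$ gives the upper bound.

(2) We use the moving plane method \cite{Se}; see \cite{GPSY} for symmetry results on V-states. Let $e$ be the direction of $P_2-Q_2$, and let $x^\mu$ be the reflection of $x$ in the line $\{x\cdot e=\mu\}$. Decrease $\mu$ until the reflection of the cap $D_2\cap\{x\cdot e>\mu\}$ touches $\Gamma_2$ off the line, or until the line meets $\Gamma_2$ orthogonally. At this critical position the reflected cap still lies in $D_2$. The line cannot have passed the bisector of $P_2$ and $Q_2$, so
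\[
\mu\ge\frac{|P_2|^2-|Q_2|^2}{2|P_2-Q_2|}\ge\frac{a_2}2 .
\]
Let $E=\{y\in D_2:\ y\cdot e<\mu,\ y^\mu\notin D_2\}$. The barycenter of $D_2$ is the origin, so $\int_E(\mu-y\cdot e)\,dy=\mu|D_2|$. For $x\in\D_{2\beta}$ with $x\cdot e>\mu$ we have $|x-y|^2-|x^\mu-y|^2=2|x-x^\mu|(\mu-y\cdot e)$, and therefore
\[
\psi_{D_2}(x^\mu)-\psi_{D_2}(x)=\frac1{2\pi}\int_E\Big(\frac1{|x^\mu-y|}-\frac1{|x-y|}\Big)dy\ge c\beta^{-3}|D_2|\,\mu|x-x^\mu| .
\]
Next, $|x|^2-|x^\mu|^2=2\mu|x-x^\mu|$, and on $\D_{2\beta}$ the function $\psi_{\D_1}$ has derivative $-\frac14+O(\beta^2)$ with respect to $|x|^2$. The gradient of $\psi_{D_1\setminus\D_1}$ vanishes at the origin by symmetry, so on $\D_{2\beta}$ it is at most $Ca_1\beta\le C\mu\beta$. Altogether,
\[
\Psi(x)-\Psi(x^\mu)\ge\mu|x-x^\mu|\big(\Omega+c\beta^{-3}|D_2|-\tfrac12-C\beta\big).
\]
In the case of touching, the left side vanishes at the touching point. In the case of orthogonality at $x_*$, the points $x_*\pm te$ lie within $O(t^2)$ of $\Gamma_2$. Since $\Psi$ is log-Lipschitz, the left side is $o(t)$ at $x=x_*+te$. In both cases the last factor is at most zero.
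\end{proof}

\begin{corollary}\label{comp}
Consider the normalized monotone V-states with $a_1=\kappa a_2$ and $\A(D)\le K$. For these, $|\Omega|$, $\ell_j^{\pm1}$, $1/z_j(0)$ and $\|\vt\|_{C^\gamma}$ are bounded in terms of $\kappa$ and $K$.
\end{corollary}

\begin{proof}
We have $1-\beta\ge2/K$. The chord from $Q_2$ to $e^{2\pi i/m}Q_2$ has length at most $2(\beta-a_2)$, and both arcs joining these points have length at least $2a_2$. Hence $\beta-a_2\ge\beta/(K+1)$, and $|D_2|\ge\pi\beta^2/(K+1)^2$. Lemma \ref{bounds} now bounds $\beta$ from below, and then bounds $|\Omega|$. The conclusion follows from Proposition \ref{apriori}, since $\vt(0)=0$.
\end{proof}

\subsection{Global continuation}
We prove Theorem \ref{main}(2). Fix $b\le b_m$ and $\Omega\in\{\Omega^\pm_m(b)\}$, and let $\kappa$ be given by Proposition \ref{spec}. We take $\ell_1=1$ and write $\ell$ for $\ell_2$. Let $\mathcal U$ be the open set of those $(s;\zeta,\ell,\Omega)\in\R\times\mathcal X_m\times(0,\infty)\times\R$ for which $\vt=s\zeta$ is a symmetric configuration. On $\mathcal U$ define
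\[
\mathcal G(s;\zeta,\ell,\Omega)\triangleq\Big(\zeta-\frac1s\,\K*H(\lambda,s\zeta),\ \frac{a_1}s-\kappa,\ \frac{a_2}s-1\Big)\in\mathcal X_m\times\R^2 .
\]
Since $H$, $a_1$ and $a_2$ vanish when $\vt=0$, the map $\mathcal G$ is analytic across $s=0$. Its derivative in $(\zeta,\ell,\Omega)$ is a compact perturbation of the identity.

Let $\mathcal Q_n\subset\mathcal U$ be the set where $|s|$, $\|\zeta\|$, $|\Omega|$, $\ell^{\pm1}$, $1/z_j(0)$ and $\A(D)$ are at most $n$. It is closed and bounded. The quotient $H(\lambda,s\zeta)/s$ is bounded on $\mathcal Q_n$, by Proposition \ref{Han} and, for small $s$, by the mean value theorem. So $\mathcal Q_n\cap\mathcal G^{-1}(0)$ is compact.

At $s=0$ the equations say that $\mathcal T\zeta=0$ and that the linearized amplitudes are $\kappa$ and $1$. They are satisfied at the given $(b,\Omega)$ by the function $\zeta$ whose radial displacement is $\frac12(\kappa,-1)\cos mt$. We call this the \emph{base point}. The derivative of $\mathcal G$ in $(\zeta,\ell,\Omega)$ is injective there: on the modes $n>m$ by Proposition \ref{spec}(2), and on the mode $m$ and the two parameters by Proposition \ref{spec}(3). It is therefore invertible, and Theorem \ref{BT} provides a curve $\mathbf c$. Let $\sigma_*\in(0,\infty]$ be the first positive time at which $s=0$.

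\emph{Step 1: the V-states are monotone for $0<\sigma<\sigma_*$.} By Proposition \ref{gal}, $w_j$ and $w_j'$ are locally the restrictions of analytic maps of $(\lambda,\vt)$ that vanish at $\vt=0$. Thus $w_j/s$ varies continuously in $C^1$ along $\mathbf c$, including at $s=0$. At the base point it is a positive multiple of $\sin mt$, so the V-states are monotone for small $\sigma>0$. Monotonicity is an open condition in $C^1$. It is closed on $(0,\sigma_*)$ by Lemma \ref{nodal}(1), because $a_2=s>0$.

\emph{Step 2: $\sigma_*=\infty$.} Suppose not. At $\sigma_*$ we have $\mathcal T\zeta=0$, and the limits of $w_j/s$ are nonnegative on $(0,\pi/m)$ and not identically zero. Their coefficients on $\sin mt$ are then positive, so $\det M_m=0$. By Proposition \ref{spec}(2), $\zeta$ has no other mode. By Proposition \ref{spec}(3), $\mathbf c(\sigma_*)$ is the base point.

Near the base point, the zeros of $\mathcal G$ form a single arc parametrized by $s$. A point of this arc with small $s>0$ is thus visited at a time $\sigma_1$ close to $0$, and again at a time $\sigma_2<\sigma_*$ close to $\sigma_*$. By Theorem \ref{BT}, $\sigma_2-\sigma_1$ is a period. Hence $s$ vanishes at the time $\sigma_2-\sigma_1\in(0,\sigma_*)$, which is a contradiction.

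\emph{Step 3: blow-up.} By Step 2 the curve is not periodic, so it eventually leaves each $\mathcal Q_n$. Suppose that $\A$ stays bounded along a sequence $\sigma_k\to\infty$. By Corollary \ref{comp} the normalizing dilations are bounded above and below, and all the quantities that define $\mathcal Q_n$ are bounded, except possibly $\|\zeta^k\|$. After extraction, $\|\zeta^k\|=\|\vt^k\|/s_k\to\infty$, and $(\lambda^k,\vt^k)$ converges.

Then $s_k\to0$. In the limit the functions $|z_j|$ are monotone with zero amplitude, so $\vt^k\to0$. By \eqref{fix}, a subsequence of $\vt^k/\|\vt^k\|$ converges to a nonzero element of $\mathcal X_m$. Its radial displacements are monotone on $(0,\pi/m)$, and their amplitudes vanish because $s_k/\|\vt^k\|\to0$. By Proposition \ref{lin} this element is zero, which is absurd. Hence $\A\to\infty$.

Finally we normalize each V-state by a dilation, whose factor depends analytically on the point of the curve. The boundaries are analytic by Proposition \ref{gal}. Different bifurcation points have different values of $\kappa=a_1/a_2$, so their curves are disjoint. This proves Theorem \ref{main}(2).

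\begin{remark}\label{sweep}\upshape
Consider a symmetric, non-annular V-state close to a bifurcation point. By compactness, $\vt/\|\vt\|$ is close to the kernel of $\mathcal T$. After a dilation, and a rotation by $\pi/m$ if necessary, the V-state is therefore a zero of $\mathcal G$ with $s>0$ near the base point, for a value $\kappa'$ close to $\kappa$. By the implicit function theorem with the parameter $\kappa'$, it lies on one of our curves. This applies to the small solutions of \cite{R}.
\end{remark}

\subsection{The limiting V-states}
We prove Theorem \ref{main}(3). Let $(\Omega^n,D^n)$ be the normalized V-states at the times $\sigma_n\to\infty$. Passing to a subsequence, we may assume that
\[
\beta^n\to\beta,\qquad a_j^n\to a_j,\qquad\chi_{D^n}\rightharpoonup f\ \text{ weakly-$*$ in }L^\infty .
\]
Then $\psi_{D^n}\to\psi_f$ uniformly. By monotonicity, each $\chi_{D^n}$ is non-increasing in $\alpha$ on $\Sigma$, and so is $f$. In Steps 1 to 4 we assume that $\beta>0$.

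We shall test Lemma \ref{nodal}(2) with fields $X=\xi(x)\,x$, where $\xi$ is smooth and alternating and its restriction to $\Sigma$ has compact support. For $g$ bounded with compact support, put
\[
\mathcal C_gX(x)\triangleq\frac1{2\pi}\int g(y)\operatorname{div}_y\frac{X(y)-X(x)}{|x-y|}\,dy .
\]
The kernel is $O(|x-y|^{-1})$ and is continuous off the diagonal. So weak-$*$ convergence of $g$, with supports in a fixed disc, implies locally uniform convergence of $\mathcal C_gX$. If $g$ is smooth near the support of $X$, then $\mathcal C_gX=X\cdot\nabla\psi_g-\psi_{X\cdot\nabla g}$. We write $\mathcal C_E$ when $g=\chi_E$.

\emph{Step 1: $f\ne0$.} Suppose that $|D^n|\to0$. Then both $D_1^n$ and $D_2^n$ converge in measure to $\D_1$. After extraction, either all $\Omega^n\ge0$, and we set $(j,k)=(1,2)$, or all $\Omega^n\le0$, and we set $(j,k)=(2,1)$. Take $\xi\ge0$ in $\Sigma$, positive somewhere on the unit circle. Let $v=\epsilon_jX\cdot\nu$ on $\Gamma^n_j$ and $v=0$ on $\Gamma_k^n$. The integral of $v$ over $\Gamma_j^n\cap\Sigma$ equals $\int_{D_j^n\cap\Sigma}\operatorname{div}X$, which has a positive limit. Lemma \ref{nodal}(2) and \eqref{var} give points $x_n\in\Gamma_j^n\cap\Sigma\cap\operatorname{supp}\xi$ such that
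\begin{equation}\label{col}
0\ge\LL v(x_n)=\mathcal C_{D_j^n}X(x_n)-\xi(x_n)\,x_n\cdot\nabla\psi_{D_k^n}(x_n)+|\Omega^n|\,\xi(x_n)|x_n|^2 .
\end{equation}
We may assume that $x_n\to x\in\Sigma$. By Fatou's lemma,
\[
\liminf\big(-x_n\cdot\nabla\psi_{D_k^n}(x_n)\big)\ge-x\cdot\nabla\psi_{\D_1}(x),
\]
where the right side is $+\infty$ if $|x|=1$. Indeed, if $k=2$, the integrand $x_n\cdot(x_n-y)|x_n-y|^{-3}$ is nonnegative on $D_2^n$. If $k=1$, we write $\psi_{D_1^n}=\psi_{\D_R}-\psi_{\D_R\setminus D_1^n}$ with $R$ large, and use that $2x_n\cdot(y-x_n)\ge-|y-x_n|^2$ for $|y|\ge|x_n|$. Now drop the last term in \eqref{col} and pass to the limit. The divergence theorem in $\D_1$ gives
\[
0\ge\frac1{2\pi}\int_{|y|=1}\frac{\xi(y)}{|x-y|}\,dl(y)=\int_{\Sigma\cap\{|y|=1\}}G(x,y)\,\xi(y)\,dl(y)\in(0,+\infty],
\]
which is a contradiction.

\emph{Step 2: $f$ is not radial.} Suppose first that $a_1=0$. Then $a_2=0$ and $f=\chi_{\mathbb A_\beta}$, with $\beta<1$ by Step 1. By Lemma \ref{bounds}(1), $\Omega^n$ is bounded. Corollary \ref{stab} then bounds $\A(D^n)$, which is false. So $a_1>0$.

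Since $|\Omega^n|a_1^n\le2\|\psi_{D^n}\|_\infty$, we may assume that $\Omega^n\to\Omega_*$. Put $\Psi_*=\psi_f+\frac{\Omega_*}2|x|^2$. We may also assume that $\Gamma_j^n$ converges in the Hausdorff distance to a compact connected set $\Gamma_j^*$. The function $\Psi_*$ is constant on $\Gamma_j^*$.

Suppose that $f$ is radial. Then $\Psi_*$ is constant on the ring $\mathcal R=\{1<|x|<1+a_1\}$, and so $f=(-\Delta)^{1/2}\psi_f$ is smooth in $\mathcal R$. If $f$ is not constant there, choose $\xi$ supported in $\mathcal R$ so that $-X\cdot\nabla f$ is nonnegative in $\Sigma$ and not identically zero. Let $v=X\cdot\nu$ on $\partial D^n$. Its integral over $\partial D^n\cap\Sigma$ tends to $-\int_\Sigma X\cdot\nabla f>0$. By \eqref{var},
\[
\LL v=\mathcal C_{D^n}X+\Omega^nx\cdot X\ \longrightarrow\ X\cdot\nabla\Psi_*-\psi_{X\cdot\nabla f}=\int_\Sigma G(\cdot,y)\,|X\cdot\nabla f|(y)\,dy>0
\]
uniformly on $\Sigma\cap\operatorname{supp}\xi$. This contradicts Lemma \ref{nodal}(2).

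So $f$ is constant on $\mathcal R$, and it vanishes for $|x|>1+a_1$. If this constant were positive, $\nabla\Psi_*$ would be unbounded near the outer circle of $\mathcal R$, whereas it is zero in $\mathcal R$. Hence $f=0$ for $|x|>1$. Then $\Psi_*$ is analytic, and therefore constant, in $\{|x|>1\}$. As $\psi_f$ tends to zero at infinity, it vanishes there. This forces $f=0$, contrary to Step 1.

\emph{Step 3: the limit is a rotating patch.} The measure $-\partial_\alpha f$ is alternating, nonnegative in $\Sigma$, and not zero. Since $G>0$, the function $\Psi_*$ is strictly decreasing in $\alpha$ on each circular arc $\overline\Sigma\cap\{|x|=r\}$, $r>0$. Consequently $\Gamma_j^*$ meets such an arc in at most one point $re^{i\alpha_j(r)}$. The function $\alpha_1$ is continuous on $[1,1+a_1]$, with $\alpha_1(1)=\pi/m$ and $\alpha_1(1+a_1)=0$. The function $\alpha_2$ is continuous on $(\beta-a_2,\beta]$, with $\alpha_2(\beta)=\pi/m$.

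It follows that $\chi_{D^n}$ converges almost everywhere to the characteristic function of a set $D_*$. In $\Sigma$, this set is given by $\alpha<\alpha_j(r)$ on the two ranges of radii above, together with the ring $\beta<r<1$. Then $\nabla\psi_{D^n}\to\nabla\psi_{D_*}$ in $L^2$, and we can pass to the limit in
\[
\int_{D^n}\nabla^\perp\big(\psi_{D^n}+\tfrac{\Omega^n}2|x|^2\big)\cdot\nabla\varphi\,dx=0,\qquad\varphi\in C_c^\infty(\R^2).
\]
So $\chi_{D_*}(e^{-i\Omega_*t}x)$ is a weak solution of \eqref{sqg}.

\emph{Step 4: the limit is singular.} Suppose that $D_*$ agrees almost everywhere with a patch domain $D'$ having $\A(D')<\infty$. Then $\partial D'\subset\Gamma_1^*\cup\Gamma_2^*$, so $\Psi_*$ takes at most two values on $\partial D'$. Thus $D'$ is a V-state, and it is analytic by Theorem \ref{reg}. The normal derivative of $\Psi_*$ tends to $-\infty$ on both sides of $\partial D'$. Hence the level set of $\Psi_*$ through a boundary point coincides locally with $\partial D'$. By connectedness, each $\Gamma_j^*$ is either contained in $\partial D'$ or disjoint from it.

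The first case occurs whenever $\alpha_j$ takes a value in $(0,\pi/m)$, and in particular for $j=1$. If the second case occurred for $j=2$, we would have $\alpha_2\equiv\pi/m$, and $\Psi_*$ would be constant on a radial segment disjoint from $\partial D'$. By analyticity it would remain constant along this ray up to the first point of $\partial D'$. This contradicts the description of the level sets.

So $\partial D'=\Gamma_1^*\cup\Gamma_2^*$. The curve $\Gamma_1^*$ surrounds the origin, and is thus a whole component of $\partial D'$. The set $\Gamma_2^*$ meets $\D_1$, and is thus a second component. Corollary \ref{stab} now bounds $\A(D^n)$, which is a contradiction.

\emph{Step 5: if $m\ge5$, then $\beta>0$.} Suppose that $\beta^n\to0$. Then $a_1^n\to0$, and by Lemma \ref{bounds} we may assume that $\Omega^n\to\Omega_*\le\frac12$. By Corollary \ref{stab}, the curves $\Gamma_1^n$ satisfy uniform arc-chord and $C^{1,\gamma}$ bounds. They converge to the unit circle.

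Near this circle, $\psi_{D_2^n}$ is the sum of the radial function $\psi_{\D_{\beta^n}}$, which tends to zero, and of a term of size $O(\beta^na_2^n)$; both statements hold in $C^2$. Moreover $a_2^n=a_1^n/\kappa\le C\|\vt_1^n\|$. So the hole contributes $o(\|\vt_1^n\|_{C^\gamma})$ to $F_1$ in the $C^\gamma$ norm. By \eqref{fix} and compactness, $\vt_1^n\to0$ in $C^\gamma$, and a subsequence of $\vt_1^n/\|\vt_1^n\|$ converges to a nonzero solution of the equation linearized at the unit disc. Proposition \ref{lin} gives $\Omega_*=S_k$ for some multiple $k$ of $m$. But
\[
S_k\ge S_5=\frac{496}{315\pi}>\frac12 .
\]
This contradiction completes the proof of Theorem \ref{main}.\qed

\end{document}
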